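\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddbar}{\partial\bar{\partial}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\loc}{{\textup{loc}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[1]{\langle#1\rangle}

\begin{document}

\title[$L^2$-optimal domains]{The structure of $L^2$-optimal domains and complete K\"ahler domains}
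\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a domain in $\CC^n$ satisfies the optimal $L^2$ estimate for $\dbar$ in every degree if and only if it is the complement of a closed pluripolar set in a pseudoconvex domain. As an application, every complete K\"ahler domain in a Stein manifold has this form. This removes all boundary hypotheses from theorems of Grauert, Ohsawa and Diederich-Pflug.
\end{abstract}

\keywords{$L^2$-optimal domains, Complete K\"ahler domains, Pluripolar sets, $L^2$ extension}

\subjclass[2020]{32T05, 32W05, 32Q15, 32U20, 32D10}

\maketitle

\section{Introduction}

Pseudoconvexity and the existence of a complete K\"ahler metric are the two standard hypotheses under which the $\dbar$-equation is solved with $L^2$ estimates \cite{Hor65,Dem82}. The first implies the second. The converse fails, since Grauert \cite{Gra56} observed that the complement of any analytic subset of a Stein manifold carries a complete K\"ahler metric.

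The question of how far a complete K\"ahler domain $D\subset\CC^n$ can be from pseudoconvex goes back to the same paper, where $D$ is shown to be pseudoconvex if $\partial D$ is real-analytic. Ohsawa \cite{Ohs80a} reached this conclusion for $C^1$ boundaries, and Diederich-Pflug \cite{DP81} under the assumption
\begin{equation}\label{eq fat}
 D=\operatorname{int}\overline D .
\end{equation}
Thin complements, which \eqref{eq fat} excludes, have been studied under regularity assumptions. The complement of a complete K\"ahler domain is complex-analytic if it is a $C^1$ submanifold of real codimension two (Ohsawa \cite{Ohs80b}), or a real-analytic set of codimension at least three (Diederich-Forn\ae ss \cite{DF82}). On the other hand, \cite{DF82} contains smooth non-complex submanifolds with complete K\"ahler complement.

More recently, the converse $L^2$ theory of Deng-Ning-Wang-Zhou \cite{DNW21,DNWZ23} has taken the estimate itself as the hypothesis. For domains it reads as follows.

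\begin{definition}[cf. \cite{DNWZ23,Ina22,LZ24a}]\label{def optimal}
Let $1\le q\le n$. A domain $D\subset\CC^n$ is \emph{$L^2$-optimal in degree $q$} if the following holds. Whenever $\phi$ is a smooth strictly plurisubharmonic function on $D$, $\omega$ is a K\"ahler metric on $D$ and $f\in L^2_{(n,q)}(D;\loc)$ is $\dbar$-closed, there is a solution of $\dbar u=f$ with
\begin{equation}\label{eq optimal}
 \int_D|u|^2_\omega e^{-\phi}dV_\omega\le\int_D\inner{B_{\omega,\phi}^{-1}f,f}_\omega e^{-\phi}dV_\omega,
 \qquad B_{\omega,\phi}:=[i\ddbar\phi,\Lambda_\omega],
\end{equation}
as soon as the last integral is finite. For $q=1$ we simply say that $D$ is \emph{$L^2$-optimal}.
\end{definition}

\begin{remark}\label{rem top}
A complete K\"ahler domain is $L^2$-optimal in every degree by Demailly's theorem \cite[Chapter VIII-(6.1)]{Dem12}. Every domain is $L^2$-optimal in degree $n$: test forms of bidegree $(n,n)$ are $\dbar$-closed, so the Bochner-Kodaira inequality and the Hahn-Banach theorem apply directly. We therefore assume $n\ge2$ throughout.
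\end{remark}

Deng-Zhang \cite{DZ21} proved that smoothly bounded $L^2$-optimal domains are pseudoconvex, and Liu-Zhang \cite{LZ24a,LZ24b} replaced smoothness by \eqref{eq fat}. Liu-Zhang also showed that $L^2$-optimality survives the removal of a closed pluripolar set \cite[Proposition 4.5]{LZ24a}. For weights and metrics, regularity assumptions in the converse theory have been weakened considerably \cite{Liu25,LZ26,Mat26,Zha26}. For domains, the results known to us leave the following open.

\begin{problem}\label{prob}
With no assumption on the boundary, which domains satisfy the optimal $L^2$ estimates? In particular, is every complete K\"ahler domain obtained from a pseudoconvex domain by removing a pluripolar set?
\end{problem}

Our starting point is an idea of Liu \cite{Liu25}. The twisting of $L^2$ minimal solutions, due to Berndtsson-Charpentier \cite{BC00} and B\l ocki \cite{Blo13}, uses nothing but the validity of \eqref{eq optimal} for all weights, so $L^2$-optimality alone yields $L^2$ extension from a point. We apply this at points which do \emph{not} belong to the domain, and obtain:

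\begin{theorem}\label{thm null}
Let $D\subset\CC^n$ be $L^2$-optimal. Then the envelope of holomorphy of $D$ is a domain $\Omega\subset\CC^n$, and $\Omega\setminus D$ has Lebesgue measure zero.
\end{theorem}

Theorem \ref{thm null} allows us to exhibit forms for which \eqref{eq optimal} is an equality. The first variation at these forms is Stokes' formula across $\Omega\setminus D$. An induction on the degree then shows that this set carries no Monge-Amp\`ere mass (Proposition \ref{prop induction}). This gives our main result.

\begin{theorem}\label{thm main}
For a domain $D\subset\CC^n$, the following are equivalent:
\begin{enumerate}
\item $D$ is $L^2$-optimal in every degree;
\item $D=\Omega\setminus A$, where $\Omega\subset\CC^n$ is a pseudoconvex domain and $A$ is a relatively closed pluripolar subset of $\Omega$.
\end{enumerate}
In particular, a domain in $\CC^2$ is $L^2$-optimal if and only if it satisfies \textup{(2)}.
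\end{theorem}

For an open subset $D$ of a complex manifold, let $D^+$ be the set of points having a neighborhood $U$ such that $U\setminus D$ is pluripolar. Then $D^+$ is open, and $D^+\setminus D$ is closed and locally pluripolar in $D^+$. The second question in Problem \ref{prob} has an affirmative answer:

\begin{theorem}\label{thm kahler}
Let $D$ be a domain in a complex manifold $X$. If $D$ carries a complete K\"ahler metric, then $D^+$ is locally pseudoconvex in $X$. If $X$ is Stein, so is $D^+$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Condition \eqref{eq fat} forces $D^+=D$, so Theorem \ref{thm kahler} contains the theorem of Diederich-Pflug.
\item By the examples of \cite{DF82}, $D^+\setminus D$ need not be analytic. The converse of Theorem \ref{thm kahler} is false, also by \cite{DF82}: take the complement of a real line in $\CC^2$. Thus it is the $L^2$ estimates, and not the metric, that condition (2) of Theorem \ref{thm main} characterizes.
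\item For $n\ge3$ we do not claim that degree one alone implies pluripolarity.
\end{enumerate}
\end{remark}

Section \ref{sec prelim} collects the twisting argument and some pluripotential theory. Section \ref{sec envelope} proves Theorem \ref{thm null}. Section \ref{sec equality} studies equality in \eqref{eq optimal}, and Section \ref{sec solution} proves Theorems \ref{thm main} and \ref{thm kahler}.

\section{Preliminaries}\label{sec prelim}

We write $\lambda$ for Lebesgue measure and $\beta:=i\ddbar|z|^2$. We fix a smooth function $\chi:\RR\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,+\infty)$.

\subsection{Twisting the minimal solution}

In degree one, \eqref{eq optimal} does not involve $\omega$. After dividing by $dz_1\wedge\dots\wedge dz_n$, it becomes
\[
 \int_D|u|^2e^{-\phi}d\lambda\le\int_D|f|^2_{i\ddbar\phi}\,e^{-\phi}d\lambda
\]
for a function $u$ and a $(0,1)$-form $f$. The next lemma is a variant of \cite[Theorem 2.3]{Liu25}, which follows \cite{BC00,Blo13}.

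\begin{lemma}\label{lem twist}
Let $D$ be $L^2$-optimal. Let $\phi,\psi$ be smooth real functions on $D$ such that $\psi$ is bounded and $\theta:=i\ddbar(\phi+\psi)>0$. Let $f$ be a smooth $\dbar$-closed $(0,1)$-form with $\int_D|f|_\theta^2e^{-\phi}d\lambda<+\infty$. Assume that $H:=|\dbar\psi|^2_\theta$ satisfies $H\le1$ on $D$ and $H\le\frac14$ on $\supp f$. Then there is $u\in L^2(D,e^{-\phi})$ with $\dbar u=f$ and
\[
 \int_D(1-H)|u|^2e^{\psi-\phi}d\lambda\le4\int_D|f|_\theta^2e^{\psi-\phi}d\lambda .
\]
\end{lemma}

\begin{proof}
The spaces $L^2(D,e^{-\phi})$ and $L^2(D,e^{-\phi-\psi})$ have the same elements, and they contain a solution by \eqref{eq optimal}. Let $u$ be the solution of least norm in the first space. Then $ue^\psi$ is orthogonal to the holomorphic functions in the second, so it has the least norm there among all functions with the same $\dbar$. By \eqref{eq optimal} for the weight $\phi+\psi$,
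\[
 \int_D|u|^2e^{\psi-\phi}d\lambda\le\int_D|f+u\dbar\psi|^2_\theta\,e^{\psi-\phi}d\lambda<+\infty .
\]
Both on and off $\supp f$ we have $|f+u\dbar\psi|_\theta^2\le2|f|_\theta^2+\frac{1+H}{2}|u|^2$. The lemma follows.
\end{proof}

\subsection{Forms of bidegree $(n,q)$}

Let $\omega$ be a K\"ahler metric. Put $\omega_q:=\omega^q/q!$, $dV_\omega=\omega_n$, $p:=n-q$ and $c_p:=i^{p^2}$. Every $(n,q)$-form equals $\sigma\wedge\omega_q$ for a unique $(p,0)$-form $\sigma$, and for any $(n,q)$-form $f$,
\begin{equation}\label{eq pairing}
 \inner{f,\sigma\wedge\omega_q}_\omega dV_\omega=c_p\,f\wedge\bar\sigma,
\end{equation}
\begin{equation}\label{eq norm}
 |\sigma\wedge\omega_q|^2_\omega dV_\omega=|\sigma|^2_\omega dV_\omega=c_p\,\sigma\wedge\bar\sigma\wedge\omega_q .
\end{equation}
Hence the pairing $\int f\wedge\xi$ identifies the $(n,q)$-forms that are square integrable against $e^{-\phi}$ isometrically with the dual of the $(0,p)$-forms that are square integrable against $e^{\phi}$.

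\subsection{Monge-Amp\`ere measures}

We use the theory of Bedford-Taylor \cite{BT82}, for which we refer to \cite{GZ17,Kli91}. Let $T$ be a closed positive current and let $w_1,\dots,w_k$ be locally bounded plurisubharmonic functions. Then $i\ddbar w_1\wedge\dots\wedge i\ddbar w_k\wedge T$ is a closed positive current, and it is weakly continuous under locally uniform convergence of the $w_j$. By the \emph{Chern-Levine-Nirenberg inequality}, its mass on a compact subset of an open set $U$ is at most $C\prod_j\sup_U|w_j|$ times the mass of $T$ on $U$. Demailly's inequality for the Monge-Amp\`ere measure of a maximum gives
\begin{equation}\label{eq contact}
 w_1\le w_2\quad\Longrightarrow\quad \mathbf 1_{\{w_1=w_2\}}(i\ddbar w_1)^n\le(i\ddbar w_2)^n .
\end{equation}

\begin{lemma}[Richberg, see {\cite[Chapter I-(5.21)]{Dem12}}]\label{lem Richberg}
Let $D\subset\Omega$ be open sets in $\CC^n$, and let $\phi_0$ be a continuous function on $\Omega$ with $i\ddbar\phi_0\ge\beta$. Then there is a continuous plurisubharmonic function $\phi$ on $\Omega$, smooth on $D$, such that $\phi_0\le\phi\le\phi_0+1$, $\phi=\phi_0$ on $\Omega\setminus D$, and $i\ddbar\phi\ge\frac12\beta$ on $D$.
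\end{lemma}

The extremal function of a compact set may be discontinuous, so Lemma \ref{lem Richberg} cannot be applied to it. We use the following substitute.

\begin{lemma}\label{lem continuous}
Let $K\subset\CC^n$ be compact and not pluripolar. Then there is a continuous plurisubharmonic function $w$ on $\CC^n$ such that $\int_K(i\ddbar w)^n>0$ and $w-M|z|^2$ is bounded for some $M>0$.
\end{lemma}

\begin{proof}
Choose $R$ with $K\subset\{|z|<R\}$, and let $U:=\{|z|<3R\}$. For a Borel set $G\subset U$, let $\capa(G)$ be the supremum of $\int_G(i\ddbar v)^n$ over plurisubharmonic functions $v$ on $U$ with $-1\le v\le0$. Let $h$ be the regularized relative extremal function of $K$ in $U$. The measure $(i\ddbar h)^n$ is carried by $K$ and has mass $\capa(K)>0$.

Let $h_j$ be the relative extremal functions of the closed $\eps_j$-neighborhoods of $K$, where $\eps_j\downarrow0$. They are continuous on $\overline U$, vanish on $\partial U$, and increase to $h$ almost everywhere. Monotone sequences converge in capacity, and $\{h\ge h_j+\eps\}$ lies in the compact set $\{h_1\le-\eps\}$. After passing to a subsequence, we may thus assume that
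\[
 G_j:=\{h\ge h_j+2^{-j}\}\quad\text{satisfies}\quad\capa(G_j)\le2^{-j-1}\capa(K),\qquad j\ge1 .
\]

Put $g:=\inf_j(h_j+2^{-j})$. Since $(h_j)$ increases, $g$ differs from $\min_{j\le m}(h_j+2^{-j})$ by at most $2^{-m}$. Hence $g$ is continuous on $\overline U$. Moreover $h_1\le g\le h$. Let $w_0$ be the largest plurisubharmonic minorant of $g$. Then $h_1\le w_0\le h$, so $w_0$ tends to $0$ at $\partial U$, and $w_0$ is continuous by Walsh's theorem \cite{Wal68}. By the comparison principle, $\mu:=(i\ddbar w_0)^n$ has total mass at least $\capa(K)$. By balayage, $\mu$ is carried by $\{w_0=g\}$.

Outside $\bigcup_jG_j$ we have $h\le g$. Therefore
\[
 \{w_0=g\}\subset\{w_0=h\}\cup\bigcup_jG_j .
\]
Now $\mu(\{w_0=h\}\setminus K)=0$ by \eqref{eq contact}, and $\mu(G_j)\le\capa(G_j)$. It follows that $\mu(K)\ge\frac12\capa(K)$. Finally, take $w:=\max\{w_0,R^{-2}|z|^2-4\}$ on $U$ and $w:=R^{-2}|z|^2-4$ elsewhere. This function equals $w_0$ near $K$.
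\end{proof}

\section{The envelope of holomorphy}\label{sec envelope}

In this section we combine division with $L^2$ extension. Skoda's division theorem \cite{Sko72} was carried over to the $L^2$-optimal setting by Liu-Zhang \cite{LZ24b}. We need only the following case, for which we give a short proof.

\begin{lemma}[cf. \cite{Sko72,LZ24b}]\label{lem division}
Let $D$ be $L^2$-optimal, $\phi$ a smooth strictly plurisubharmonic function on $D$, $a\in\CC^n$ and $s>n-1$. If $g\in\OO(D)$ satisfies
\[
 \|g\|^2:=\int_D|g|^2|z-a|^{-2s-2}e^{-\phi}d\lambda<+\infty,
\]
then $g=\sum_j(z_j-a_j)g_j$ with $g_1,\dots,g_n\in\OO(D)$.
\end{lemma}

\begin{proof}
Assume $a=0$, and let $L:=\log(|z|^2+\eps^2)$. Then
\[
 \sum_j\Big|\dbar\frac{\partial L}{\partial z_j}\Big|^2_{i\ddbar L}=\sum_j\frac{\partial^2L}{\partial z_j\partial\bar z_j}=\Big(n-1+\frac{\eps^2}{|z|^2+\eps^2}\Big)e^{-L}.
\]
Apply \eqref{eq optimal} with the weight $sL+\phi$ to each form $\dbar(g\,\partial L/\partial z_j)$. We obtain $G^\eps\in\OO(D)^n$ with
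\[
 \int_D\big|g\bar ze^{-L}-G^\eps\big|^2e^{-sL-\phi}d\lambda
 \le\frac1s\int_D\Big(n-1+\frac{\eps^2}{|z|^2+\eps^2}\Big)|g|^2e^{-(s+1)L-\phi}d\lambda .
\]
As $\eps\to0$, the right-hand side tends to $b^2\|g\|^2$, where $b^2:=(n-1)/s<1$. The $G^\eps$ are locally uniformly bounded on $D\setminus\{0\}$, hence on $D$ by the maximum principle. By Fatou's lemma, a limit $G\in\OO(D)^n$ satisfies
\[
 \int_D\Big|\frac{g\bar z}{|z|^2}-G\Big|^2|z|^{-2s}e^{-\phi}d\lambda\le b^2\|g\|^2 .
\]
The Cauchy-Schwarz and triangle inequalities give
\[
 \Big\|g-\sum_jz_jG_j\Big\|\le b\|g\|,\qquad\int_D|G|^2|z|^{-2s}e^{-\phi}d\lambda\le4\|g\|^2 .
\]
Repeat the construction with $g-\sum_jz_jG_j$ in place of $g$, and so on. The resulting series of vectors $G$ converges locally uniformly to the required $(g_1,\dots,g_n)$.
\end{proof}

\begin{theorem}[=Theorem \ref{thm null}]
Let $D\subset\CC^n$ be $L^2$-optimal. Then the envelope of holomorphy of $D$ is a domain $\Omega\subset\CC^n$, and $\lambda(\Omega\setminus D)=0$.
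\end{theorem}

\begin{proof}
Let $\pi:\widetilde D\to\CC^n$ be the envelope of holomorphy. It is a Stein Riemann domain containing $D$, and every $g\in\OO(D)$ has a unique extension $\tilde g\in\OO(\widetilde D)$.

\emph{Step 1: $\pi$ is injective.} Let $x\in\widetilde D$ and $a:=\pi(x)$. Suppose first that $a\in D$. Lemma \ref{lem division} applies to every $g\in\OO(D)$ with $g(a)=0$, if we take $s=n-\frac12$ and $\phi=|z|^2+\log(1+|g|^2)$. It gives $\tilde g(x)=0$. Since $\OO(\widetilde D)$ separates points, $x=a$. Thus every point of $D$ has exactly one preimage.

For arbitrary $x$, the equation $\sum_j(z_j-a_j)g_j=1$ has no solution in $\OO(D)$, since it would persist at $x$. By Lemma \ref{lem division} with $\phi=|z|^2$, for every neighborhood $V$ of $a$,
\begin{equation}\label{eq diverge}
 \int_{D\cap V}|z-a|^{-2n-2\eps}d\lambda=+\infty\qquad\text{for all }\eps>0 .
\end{equation}
In particular $a\in\overline D$. If $a$ had two preimages, so would all nearby points, including some points of $D$. Hence $\pi$ is injective, and we identify $\widetilde D$ with the pseudoconvex domain $\Omega:=\pi(\widetilde D)$.

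\emph{Step 2: extension from a point of $\Omega\setminus D$.} We claim that
\begin{equation}\label{eq density}
 \liminf_{r\to0}m(r)>0,\qquad m(r):=r^{-2n}\lambda(D\cap\{|z-a|<r\}),
\end{equation}
for every $a\in\Omega\setminus D$. By Lebesgue's density theorem, this will complete the proof.

Assume $a=0$. For small $r>0$, put $\eps:=1/\log(1/r)$ and
\begin{align*}
 t&:=1+\log\frac{1+|z|^2}{r^2+|z|^2}, & y(t)&:=t+\log t,\\
 \phi&:=(n+\eps)\log|z|^2+3|z|^2, & \psi&:=-\log y(t).
\end{align*}
The choice of $y$ is taken from Chen's proof of the Ohsawa-Takegoshi theorem \cite{Chen11}; see also \cite{CWW15}. The function $\phi$ is smooth on $D$ because $0\notin D$, and $\psi$ is bounded. We have $t\ge1$, $y\ge t$, $1\le y'\le2$, $y''<0$ and
\[
 -i\ddbar t\ge\frac{r^2}{(r^2+|z|^2)^2}\,\beta-\beta .
\]
Therefore
\[
 \theta:=i\ddbar(\phi+\psi)\ge\beta+\frac{y'}{y}\,\frac{r^2}{(r^2+|z|^2)^2}\,\beta+\frac{(y')^2-yy''}{y^2}\,i\partial t\wedge\dbar t .
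\]
The last term shows that
\[
 H:=|\dbar\psi|^2_\theta\le H_0(t):=\frac{(y')^2}{(y')^2-yy''}<1 .
\]

Let $f:=\dbar(\chi(|z|/r))$ on $D$. Its support lies in $\{r/2\le|z|\le r\}$. There we have $\theta\ge\frac{y'}{4r^2y}\beta$ and $|\dbar t|_\beta\le\frac1{2r}$. So on $\supp f$, for small $r$,
\[
 H\le\frac{y'}y\le\frac2t\le\frac14,\qquad|f|^2_\theta\le Cy=Ce^{-\psi},\qquad e^{-\phi}\le Cr^{-2n}.
\]
Here we used $r^{-2\eps}=e^2$, and $C$ denotes constants independent of $r$. Lemma \ref{lem twist} gives $u_r\in L^2(D,e^{-\phi})$ with $\dbar u_r=f$ and
\begin{equation}\label{eq OT}
 \int_D\frac{1-H_0(t)}{y(t)}\,|u_r|^2e^{-\phi}d\lambda\le C\,m(r).
\end{equation}

The function $g_r:=\chi(|z|/r)-u_r$ is holomorphic on $D$, so it extends to $\Omega$. At points of $D$ near $0$ we have $u_r=1-g_r$. Since $u_r\in L^2(D,e^{-\phi})$, \eqref{eq diverge} forces $g_r(0)=1$.

Suppose that $m(r_k)\to0$ for some $r_k\to0$. On a fixed compact subset of $D$, we have $g_r=-u_r$ for small $r$, and the weight in \eqref{eq OT} has a positive lower bound independent of $r$. Hence $g_{r_k}\to0$ in $\OO(D)$. The restriction map $\OO(\Omega)\to\OO(D)$ is a continuous bijection of Fr\'echet spaces, so $g_{r_k}\to0$ in $\OO(\Omega)$ as well. This contradicts $g_{r_k}(0)=1$ and proves \eqref{eq density}.
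\end{proof}

\section{Equality in the optimal $L^2$ estimate}\label{sec equality}

In this section $D$ is $L^2$-optimal in every degree, $\Omega$ is its envelope of holomorphy, and $A:=\Omega\setminus D$. Put $\delta(z):=\min\{1,\operatorname{dist}(z,\partial\Omega)\}$, so that $-\log\delta$ is continuous and plurisubharmonic on $\Omega$.

We call a function $\phi$ \emph{admissible} if it is continuous on $\Omega$, smooth on $D$, and there are $c,M>0$ such that
\[
 i\ddbar\phi\ge c\beta\ \text{ on }\Omega,\qquad\phi-M|z|^2+2n\log\delta\ \text{ is bounded.}
\]
Such a function is an exhaustion of $\Omega$. We always take $\omega:=i\ddbar\phi$. This is a K\"ahler metric on $D$, and its powers are closed positive currents on $\Omega$.

Let $L^2_q(\phi)$ be the Hilbert space of $(n,q)$-forms on $D$ with $\|f\|^2=\int_D|f|^2_\omega e^{-\phi}dV_\omega<+\infty$. Since $\omega^q$ has locally finite mass in $\Omega$, \eqref{eq pairing} and \eqref{eq norm} show that such forms have coefficients in $L^1(\Omega;\loc)$. Thus they define currents on $\Omega$.

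Fix $1\le q\le n$ and put $S:=\omega^{q-1}\wedge\beta^{n-q}$. For real functions that are continuous on $\Omega$ and smooth on $D$, we write $v_j\rightsquigarrow v$ if their supports lie in a fixed compact subset of $\Omega$, $v_j\to v$ uniformly, and
\[
 \int_Di\partial(v_j-v)\wedge\dbar(v_j-v)\wedge S\to0 .
\]
Let $\phi_j$ be the standard regularizations of $\phi$ by convolution. They are defined near any given compact subset of $\Omega$ for large $j$.

\begin{lemma}\label{lem admissible}
Let $\phi$ be admissible.
\begin{enumerate}
\item The integrals $\int_\Omega e^{-\phi}\,\omega\wedge S$ and $\int_De^{-\phi}\,i\partial\phi\wedge\dbar\phi\wedge S$ are finite.
\item For $\eta\in C_c^\infty(\Omega,\RR)$ and $F\in C^\infty(\RR,\RR)$, we have $\eta F(\phi_j)\rightsquigarrow\eta F(\phi)$ and $\eta e^{\phi_j-\phi}\rightsquigarrow\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu$ be the sum of the two measures being integrated. On the ball $B(z,\delta(z)/2)$, the oscillation of $\phi$ is at most $C(1+|z|)$. If $\phi_*$ is the infimum of $\phi$ on this ball, then $(\phi-\phi_*)^2$ is plurisubharmonic there, and $i\ddbar(\phi-\phi_*)^2\ge2i\partial\phi\wedge\dbar\phi$ at points of $D$. The rescaled Chern-Levine-Nirenberg inequality gives
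\[
 \mu\big(B(z,\delta(z)/4)\big)\le C\delta(z)^{2n}(1+|z|)^{n+1}e^{-M|z|^2+M|z|}.
\]
Since $\delta$ is $1$-Lipschitz, Fubini's theorem yields
\[
 \mu(\Omega)\le C\int_\Omega\delta(z)^{-2n}\mu\big(B(z,\delta(z)/4)\big)\,d\lambda(z)<+\infty .
\]

(2) Let $0\le\zeta\in C_c^\infty(\Omega)$ and $v:=\phi_k-\phi_j$. Since $S$ is closed,
\[
 2\int_\Omega\zeta\,i\partial v\wedge\dbar v\wedge S=\int_\Omega v^2\,i\ddbar\zeta\wedge S-2\int_\Omega\zeta v\,i\ddbar v\wedge S\le C\sup_{\supp\zeta}|v| ,
\]
with $C$ independent of $j,k$ by the Chern-Levine-Nirenberg inequality. Let $k\to\infty$ and use Fatou's lemma on $D$. We find
\[
 \int_D\zeta\,i\partial(\phi-\phi_j)\wedge\dbar(\phi-\phi_j)\wedge S\le C\sup_{\supp\zeta}|\phi-\phi_j|\to0 .
\]
Both assertions follow from this, (1) and the chain rule.
\end{proof}

It is classical that the first derivatives of the weight give equality in H\"ormander's estimate, as they do in the Brascamp-Lieb inequality. We use their analogues in each degree.

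\begin{proposition}\label{prop induction}
For $0\le q\le n$ and every admissible $\phi$:
\begin{enumerate}
\item[$(a_q)$] the measure $\omega^q\wedge\beta^{n-q}$ has no mass on $A$;
\item[$(b_q)$] every $f\in L^2_q(\phi)$ that is $\dbar$-closed on $D$ is $\dbar$-closed on $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
The case $q=0$ is Theorem \ref{thm null}. Let $q\ge1$, and assume $(a_{q-1})$ and $(b_{q-1})$ for all admissible functions. Put $p:=n-q$, let $\gamma:=dz_I$ with $|I|=p$, and define
\[
 T:=c_p\,\gamma\wedge\bar\gamma\wedge\omega_{q-1}\ \text{ on }\Omega,\qquad u_0:=\partial\phi\wedge\gamma\wedge\omega_{q-1}\ \text{ on }D .
\]
Then $0\le T\le S$, and $T$ has no mass on $A$ by $(a_{q-1})$. On $D$ we have $\dbar u_0=iq\,\gamma\wedge\omega_q$. By \eqref{eq norm},
\begin{equation}\label{eq u0}
 \|u_0\|^2=\int_De^{-\phi}\,i\partial\phi\wedge\dbar\phi\wedge T,\qquad\frac1q\|\dbar u_0\|^2=\int_De^{-\phi}\,\omega\wedge T .
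\end{equation}
Both are finite by Lemma \ref{lem admissible}.

Let $\mathcal D$ be the space of $u\in L^2_{q-1}(\phi)$ such that $\dbar u$, computed on $D$, belongs to $L^2_q(\phi)$. Let $P$ be the orthogonal projection of $L^2_{q-1}(\phi)$ onto $\Ker\dbar$. Since $B_{\omega,\phi}$ is multiplication by $q$, \eqref{eq optimal} implies
\begin{equation}\label{eq Q}
 Q(u):=\frac1q\|\dbar u\|^2-\|u-Pu\|^2\ge0\qquad\text{for all }u\in\mathcal D .
\end{equation}

We shall use the compactly supported functions $e_k:=\chi(\phi/k)e^{-\phi}$. By Lemma \ref{lem admissible}, each $e_k$ is a $\rightsquigarrow$-limit of test functions on $\Omega$. Moreover $de_k=-\tau_ke^{-\phi}d\phi$ on $D$, where the $\tau_k$ are uniformly bounded and tend to $1$ pointwise.

\emph{Step 1: $Pu_0=0$.} Let $g\in L^2_{q-1}(\phi)$ be $\dbar$-closed on $D$. By $(b_{q-1})$,
\[
 \int_Dg\wedge\dbar v\wedge\bar\gamma=0\qquad\text{for }v\in C^\infty_c(\Omega,\RR).
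\]
Since $|\partial v\wedge\gamma|^2_\omega dV_\omega=i\partial v\wedge\dbar v\wedge T$, this identity passes to $\rightsquigarrow$-limits, so it holds for $v=e_k$. By dominated convergence, $\int_Dg\wedge\dbar\phi\wedge\bar\gamma\,e^{-\phi}=0$. In view of \eqref{eq pairing}, this says that $g$ is orthogonal to $u_0$.

\emph{Step 2: proof of $(a_q)$.} For $v\in C_c^\infty(\Omega,\RR)$, Stokes' formula gives
\[
 \int_\Omega v\,i\ddbar\phi_j\wedge T=-\int_\Omega i\partial v\wedge\dbar\phi_j\wedge T .
\]
The last integral may be taken over $D$. Letting $j\to\infty$ and using Lemma \ref{lem admissible}, we get
\[
 \int_\Omega v\,\omega\wedge T=-\int_Di\partial v\wedge\dbar\phi\wedge T .
\]
This identity also passes to $v=e_k$. As $k\to\infty$, it becomes $\int_\Omega e^{-\phi}\omega\wedge T=\|u_0\|^2$. Together with \eqref{eq u0}, \eqref{eq Q} and Step 1, this yields
\[
 0\le Q(u_0)=\int_De^{-\phi}\omega\wedge T-\int_\Omega e^{-\phi}\omega\wedge T=-\int_Ae^{-\phi}\omega\wedge T\le0 .
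\]
Summing over $I$ proves $(a_q)$. We have also shown that $Q(u_0)=0$.

\emph{Step 3: proof of $(b_q)$.} The Hermitian form $Q$ is non-negative and vanishes at $u_0$, so $u_0$ lies in its kernel. That is, $\frac1q\inner{\dbar u,\dbar u_0}=\inner{u,u_0}$ for all $u\in\mathcal D$. By \eqref{eq pairing} and the relation $c_{p+1}=(-1)^pic_p$, this is the identity
\begin{equation}\label{eq Stokes}
 \int_D\dbar u\wedge v\bar\gamma=(-1)^p\int_Du\wedge\dbar v\wedge\bar\gamma,\qquad u\in\mathcal D,
\end{equation}
for $v=e^{-\phi}$.

Now we vary the weight. Let $\eta\in C_c^\infty(\Omega,\RR)$. For small $s>0$, the function $\phi-\log(1+s\eta)$ is admissible and its Levi form lies between $\omega/2$ and $2\omega$. It therefore defines the same space $\mathcal D$, and \eqref{eq Stokes} holds for $v=(1+s\eta)e^{-\phi}$. By subtraction, it holds for $v=\eta e^{-\phi}$. Replace $\eta$ by $\eta e^{\phi_j}$ and apply Lemma \ref{lem admissible}. We conclude that \eqref{eq Stokes} holds for $v=\eta$.

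Since $\eta$ and $I$ are arbitrary, for $u\in\mathcal D$ the form $\dbar u$ computed on $D$ is also the $\dbar$ of the current $u$ on $\Omega$. Finally, if $f\in L^2_q(\phi)$ is $\dbar$-closed on $D$, then $f=\dbar u$ for some $u\in\mathcal D$ by \eqref{eq optimal}. So $f$ is $\dbar$-exact on $\Omega$, which proves $(b_q)$.
\end{proof}

\section{Solution to Problem \ref{prob}}\label{sec solution}

We first show that pluripolar sets can be removed in every degree; for degree one, compare \cite[Proposition 4.5]{LZ24a}. The proof adapts Demailly's perturbation of the metric \cite{Dem82}. As $\Omega\setminus A$ need not be complete K\"ahler, we let the metric vary with the cut-off function.

\begin{proposition}\label{prop sufficient}
Let $\Omega\subset\CC^n$ be a pseudoconvex domain and $A\subset\Omega$ a relatively closed pluripolar set. Then $D=\Omega\setminus A$ is $L^2$-optimal in every degree.
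\end{proposition}

\begin{proof}
Let $\phi,\omega,f$ be as in Definition \ref{def optimal}, and let $J<+\infty$ be the right-hand side of \eqref{eq optimal}. For forms of bidegree $(0,\cdot)$, write $\|\xi\|^2_\omega:=\int_D|\xi|^2_\omega e^{\phi}dV_\omega$. By duality and the Hahn-Banach theorem, it suffices to prove
\begin{equation}\label{eq dual}
 \Big|\int_Df\wedge\xi\Big|\le J^{1/2}\|\dbar\xi\|_\omega
\end{equation}
for each smooth $(0,n-q)$-form $\xi$ with compact support in $D$. Fix such a form.

By Josefson's theorem (see \cite{Kli91}), there is a plurisubharmonic function $v\not\equiv-\infty$ on $\CC^n$ with $v=-\infty$ on $A$. Let $v_j\downarrow v$ be smooth and plurisubharmonic. Choose $\kappa\in C^\infty(\RR)$ with $\kappa',\kappa''>0$ and $\kappa(t)=1/\log(-t)$ for $t\ll0$. Then the plurisubharmonic functions $\kappa(v_j)$ are locally uniformly bounded. The decreasing function $\ell(t):=\int_t^0\sqrt{\kappa''(s)}\,ds$ tends to $+\infty$ as $t\to-\infty$, and
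\begin{equation}\label{eq kappa}
 i\partial\ell(v_j)\wedge\dbar\ell(v_j)\le i\ddbar\kappa(v_j).
\end{equation}

Let $\rho\ge0$ be a smooth plurisubharmonic exhaustion of $\Omega$. For $0<\eps<1$ and $R>1$, set
\[
 \omega':=\omega+\eps\,i\ddbar\big(\phi+\rho^2+\kappa(v_j)\big),\qquad\zeta:=\chi(\ell(v_j)/R)\,\chi(\rho/R).
\]
Here $j=j(R)$ is so large that $\ell(v_j)>R$ on the compact set $A\cap\{\rho\le R\}$. Then $\zeta$ has compact support in $D$, and $|\dbar\zeta|_{\omega'}\le C/(R\sqrt\eps)$. We have $\zeta=1$ outside the set
\[
 E_R:=D\cap\big(\{\ell(v)>R/2\}\cup\{\rho>R/2\}\big),
\]
which decreases to a null set as $R\to\infty$. By \eqref{eq norm} and the Chern-Levine-Nirenberg inequality near $\supp\xi$,
\begin{equation}\label{eq uniform}
 \|\xi\|_{\omega'}\le C,\qquad\|\dbar\xi\|^2_{\omega'}\le\|\dbar\xi\|^2_\omega+C\eps,
\end{equation}
with $C$ independent of $j$ and $\eps$.

We now work in the $L^2$ spaces of $(n,\cdot)$-forms defined by $\omega'$ and $e^{-\phi}$. Let $\vartheta$ be the formal adjoint of $\dbar$, and $B':=B_{\omega',\phi}$. Since $\omega'\ge\eps\,i\ddbar\phi$, we have $B'\le q/\eps$. Since $\omega'\ge\omega$, \cite[Chapter VIII-(6.3)]{Dem12} gives
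\[
 \inner{(B')^{-1}f,f}_{\omega'}dV_{\omega'}\le\inner{B_{\omega,\phi}^{-1}f,f}_\omega dV_\omega .
\]
In particular $f$ is square integrable.

Let $\alpha$ be the test form with $\inner{g,\alpha}=\int_Dg\wedge\xi$ for all $g$. Then $\|\alpha\|=\|\xi\|_{\omega'}$ and $\|\vartheta\alpha\|=\|\dbar\xi\|_{\omega'}$. The orthogonal projection $\alpha_1$ of $\alpha$ onto $\Ker\dbar$ satisfies $\dbar\alpha_1=0$ and $\vartheta\alpha_1=\vartheta\alpha$, so it is smooth by ellipticity. The Bochner-Kodaira inequality for the test form $\zeta\alpha_1$ gives
\[
 \inner{B'\zeta\alpha_1,\zeta\alpha_1}^{1/2}\le\|\vartheta(\zeta\alpha_1)\|+\|\dbar(\zeta\alpha_1)\|\le\|\vartheta\alpha\|+\frac{C}{R\sqrt\eps}\|\alpha\| .
\]
Write $\inner{f,\alpha}=\inner{f,\zeta\alpha_1}+\inner{f,(1-\zeta)\alpha_1}$, and apply the Cauchy-Schwarz inequality to each term:
\begin{align*}
 \Big|\int_Df\wedge\xi\Big|\le{}&J^{1/2}\Big(\|\dbar\xi\|_{\omega'}+\frac{C}{R\sqrt\eps}\|\xi\|_{\omega'}\Big)\\
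 &+\Big(\frac q\eps\int_{E_R}\inner{B_{\omega,\phi}^{-1}f,f}_\omega e^{-\phi}dV_\omega\Big)^{1/2}\|\xi\|_{\omega'} .
\end{align*}
Let $R\to\infty$ and then $\eps\to0$. By \eqref{eq uniform}, we obtain \eqref{eq dual}.
\end{proof}

\begin{remark}\label{rem removable}
By \eqref{eq kappa}, as $R\to\infty$ the functions $\chi(\ell(v_j)/R)$ tend to $1$ almost everywhere and their gradients tend to $0$ in $L^2_\loc$, uniformly in $j$. For large $j$, they vanish near any given compact subset of $A$. This recovers the well-known fact that an equation $\dbar u=f$ between locally square integrable forms extends across a relatively closed pluripolar subset of any open set.
\end{remark}

\begin{theorem}[=Theorem \ref{thm main}]
A domain $D\subset\CC^n$ is $L^2$-optimal in every degree if and only if it is the complement of a relatively closed pluripolar set in a pseudoconvex domain.
\end{theorem}

\begin{proof}
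Sufficiency is Proposition \ref{prop sufficient}. Conversely, let $D$ be $L^2$-optimal in every degree, and let $\Omega$, $A$ and $\delta$ be as in Section \ref{sec equality}. Suppose that $A$ is not pluripolar. Being $\sigma$-compact, it contains a non-pluripolar compact set $K$. Take $w$ from Lemma \ref{lem continuous}, and apply Lemma \ref{lem Richberg} to
\[
 \phi_0:=w+|z|^2-2n\log\delta .
\]
The resulting plurisubharmonic function $\phi$ satisfies $i\ddbar\phi\ge\frac12\beta$ on $D$, hence on $\Omega$ because $\lambda(A)=0$. So $\phi$ is admissible. Since $\phi_0\le\phi$ with equality on $K$, \eqref{eq contact} gives
\[
 \int_K(i\ddbar\phi)^n\ge\int_K(i\ddbar\phi_0)^n\ge\int_K(i\ddbar w)^n>0 .
\]
This contradicts $(a_n)$ in Proposition \ref{prop induction}. The assertion of Theorem \ref{thm main} about $\CC^2$ follows from Remark \ref{rem top}.
\end{proof}

\begin{theorem}[=Theorem \ref{thm kahler}]
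If a domain $D$ in a complex manifold $X$ carries a complete K\"ahler metric, then $D^+$ is locally pseudoconvex in $X$. If $X$ is Stein, so is $D^+$.
\end{theorem}

\begin{proof}
Let $U\subset X$ be a coordinate ball, which we identify with a ball in $\CC^n$, and let $G$ be a component of $D\cap U$. The sum of complete K\"ahler metrics of $D$ and $U$ is complete on $G$. So $G$ is $L^2$-optimal in every degree by Remark \ref{rem top}.

The same is true of $G^+\subset U$. Indeed, given data on $G^+$, we solve the equation on $G$ and extend it by Remark \ref{rem removable}. By Theorem \ref{thm main}, $G^+=\Omega\setminus A$ with $\Omega$ pseudoconvex and $A$ pluripolar. Then $\Omega\setminus G$ is pluripolar, so $\Omega\subset G^+$. Thus $G^+=\Omega$ is pseudoconvex.

A closed pluripolar set has no interior and does not disconnect a ball. Hence $D^+\cap U$ is the disjoint union of the domains $G^+$, and $D^+$ is locally pseudoconvex. Finally, a locally pseudoconvex domain in a Stein manifold is Stein by the theorem of Docquier-Grauert \cite{DG60}.
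\end{proof}

\begin{thebibliography}{99}

\bibitem{BT82} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{BC00} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{Blo13} Z. B\l ocki, \emph{Suita conjecture and the Ohsawa-Takegoshi extension theorem}, Invent. Math. \textbf{193} (2013), 149--158.

\bibitem{Chen11} B.-Y. Chen, \emph{A simple proof of the Ohsawa-Takegoshi extension theorem}, arXiv:1105.2430.

\bibitem{CWW15} B.-Y. Chen, J. Wu and X. Wang, \emph{Ohsawa-Takegoshi type theorem and extension of plurisubharmonic functions}, Math. Ann. \textbf{362} (2015), 305--319.

\bibitem{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

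\bibitem{Dem12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{DNW21} F. Deng, J. Ning and Z. Wang, \emph{Characterizations of plurisubharmonic functions}, Sci. China Math. \textbf{64} (2021), 1959--1970.

\bibitem{DNWZ23} F. Deng, J. Ning, Z. Wang and X. Zhou, \emph{Positivity of holomorphic vector bundles in terms of $L^p$-estimates for $\dbar$}, Math. Ann. \textbf{385} (2023), 575--607.

\bibitem{DZ21} F. Deng and X. Zhang, \emph{Characterizations of curvature positivity of Riemannian vector bundles and convexity or pseudoconvexity of bounded domains in $\RR^n$ or $\CC^n$ in terms of $L^2$-estimate of $d$ or $\dbar$ equation}, J. Funct. Anal. \textbf{281} (2021).

\bibitem{DF82} K. Diederich and J. E. Forn\ae ss, \emph{Thin complements of complete K\"ahler domains}, Math. Ann. \textbf{259} (1982), 331--341.

\bibitem{DP81} K. Diederich and P. Pflug, \emph{\"Uber Gebiete mit vollst\"andiger K\"ahlermetrik}, Math. Ann. \textbf{257} (1981), 191--198.

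\bibitem{DG60} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140} (1960), 94--123.

\bibitem{Gra56} H. Grauert, \emph{Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik}, Math. Ann. \textbf{131} (1956), 38--75.

\bibitem{GZ17} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{Hor65} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\dbar$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{Ina22} T. Inayama, \emph{Nakano positivity of singular Hermitian metrics and vanishing theorems of Demailly-Nadel-Nakano type}, Algebr. Geom. \textbf{9} (2022), 69--92.

\bibitem{Kli91} M. Klimek, \emph{Pluripotential theory}, Oxford University Press, 1991.

\bibitem{Liu25} Z. Liu, \emph{An optimal $L^2$ extension for continuous $L^2$-optimal Hermitian metrics}, arXiv preprint, June 2025.

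\bibitem{LZ24a} Z. Liu and X. Zhang, \emph{A new characterization of $L^2$-domains of holomorphy with null thin complements via $L^2$-optimal conditions}, arXiv:2401.05082.

\bibitem{LZ24b} Z. Liu and X. Zhang, \emph{Skoda's $L^2$ division theorem for $L^2$-optimal pairs}, arXiv:2411.15670.

\bibitem{LZ26} Z. Liu and X. Zhang, \emph{From the optimal $L^2$-estimates $(p,n)$ and $(n,p)$-forms to uniform Griffiths $p$-positivity via convolution and restriction}, arXiv:2610.28236.

\bibitem{Mat26} S. Matsumura, \emph{A characterization of Griffiths semipositivity by top-degree optimal $\dbar$-estimates}, arXiv:2610.25900.

\bibitem{Ohs80a} T. Ohsawa, \emph{On complete K\"ahler domains with $C^1$-boundary}, Publ. Res. Inst. Math. Sci. \textbf{16} (1980), 929--940.

\bibitem{Ohs80b} T. Ohsawa, \emph{Analyticity of complements of complete K\"ahler domains}, Proc. Japan Acad. Ser. A \textbf{56} (1980), 484--487.

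\bibitem{Sko72} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. \textbf{5} (1972), 545--579.

\bibitem{Wal68} J. B. Walsh, \emph{Continuity of envelopes of plurisubharmonic functions}, J. Math. Mech. \textbf{18} (1968), 143--148.

\bibitem{Zha26} X. Zhang, \emph{Pseudoconvex exhaustions of Hartogs domains associated with $L^2$-optimal pairs}, arXiv:2610.25294.

\end{thebibliography}

\end{document}
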